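\documentclass{amsart}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathsf M}
\newcommand{\av}[1]{\langle #1\rangle}

\title[The Gross-Pitaevskii model with a strong moving impurity]{On the Gross-Pitaevskii model with a strong moving impurity: Josephson dynamics and drag law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the one-dimensional Gross-Pitaevskii equation with non-zero conditions at infinity and a delta impurity of strength $\gamma$ moving at speed $v$. For $\gamma$ large and $v$ small we determine, to leading order, the long-time behavior near the impurity of every finite-energy solution, both below and above the critical velocity $v_{cr}$. First, we prove that the phase difference across the impurity obeys the overdamped Josephson equation, whose solutions slip periodically above the threshold. Second, we prove that the mean drag is $\sqrt{(v^2-v_{cr}^2)_+/2}$ up to a smaller error. The estimates concern infinite time averages, and their constants do not depend on the initial datum. The main step is a radiation condition for the emitted nonlinear waves, which we derive from the Lax pair on the two half-lines.
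\end{abstract}
\maketitle

\section{Introduction}
A laser beam dragged through a Bose-Einstein condensate heats it only when its speed exceeds a threshold \cite{raman}. Frisch, Pomeau and Rica \cite{FPR} found this transition to dissipation in simulations of the Gross-Pitaevskii equation. Its basic one-dimensional model, studied by Hakim \cite{hakim}, reads in the frame of the impurity
\begin{equation}\tag{GP-$\delta$}\label{GP}
i\partial_tu+\partial_x^2u-iv\partial_xu-\gamma\delta(x)u+(1-|u|^2)u=0,\qquad \gamma>0,\quad v\ge0,
\end{equation}
with data in the energy space $\mathcal E=\{u\in H^1_{loc}(\R):\ \partial_xu\in L^2,\ 1-|u|^2\in L^2\}$.

Stationary solutions exist exactly for $v\le v_{cr}(\gamma)$ \cite{hakim,maris}. The explicit formula for the threshold gives
\begin{equation}\label{vcr}
v_{cr}(\gamma)=\gamma^{-1}+O(\gamma^{-3})\qquad\text{as }\gamma\to\infty.
\end{equation}
Building on the work of Ianni, Le Coz and Royer \cite{ILR} for $v=0$, Antonelli and Caliaro \cite{AC} proved that \eqref{GP} is globally well-posed in $\mathcal E$, with $u-u_0\in C^0(\R,H^1)$. They showed that the energy and the transferred momentum,
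\[
E(t)=\int_\R\Bigl(\frac12|\partial_xu|^2+\frac14(1-|u|^2)^2\Bigr)dx+\frac\gamma2|u(0,t)|^2,\qquad
P(t)=\frac12\Im\int_\R(\bar u-\bar u_0)\,\partial_x(u+u_0)\,dx,
\]
are related by
\begin{equation}\label{EP}
E(t)=E(0)+vP(t),
\end{equation}
and that $E$ grows at most exponentially. For $v<v_{cr}$ they also proved that the stationary state of higher minimal density is orbitally stable. In higher dimensions, stationary flows past an obstacle were constructed by Lin and Wei \cite{LW}.

These results do not describe the dissipative motion itself. Simulations \cite{hakim,PB} indicate that above $v_{cr}$ the flow becomes periodic near the impurity, that it feels a drag (see also \cite{pavloff}), and that the period diverges like $(v-v_{cr})^{-1/2}$. Our goal is to prove this picture, at leading order, for a strong impurity. The small parameter is
\[
\e=v+\gamma^{-1}.
\]
By \eqref{vcr}, the regime $\e\ll1$ contains the transition. No assumption is made on the size, regularity or decay of $u_0\in\mathcal E$.

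\subsection{The phase dynamics}
A strong impurity nearly cuts the fluid in two halves, each with its own phase. Our first result identifies the law of these phases.

\begin{theorem}\label{thm1}
There are absolute constants $\e_0,C>0$ with the following property. Let $\e\le\e_0$, and let $u$ be the solution of \eqref{GP} with an arbitrary datum $u_0\in\mathcal E$. There exist locally absolutely continuous functions $\phi_\pm:[0,\infty)\to\R$ such that the following assertions hold, with $\Theta=\phi_--\phi_+$.
\begin{itemize}
\item[i)] We have
\[
\dot\phi_\pm=\mp\frac1{\sqrt2}\Bigl(v-\frac{\sin\Theta}{\gamma}\Bigr)+r_\pm,\qquad
\limsup_{T\to\infty}\frac1T\int_0^T|r_\pm|\,dt\le C\e^{12/11}.
\]
\item[ii)] For all $L,\delta>0$ there is $\e_1>0$, depending only on $L$ and $\delta$, such that for $\e\le\e_1$
\[
\max_\pm\sup_{0\le x\le L}\bigl|u(\pm x,t)-e^{i\phi_\pm(t)}\tanh(x/\sqrt2)\bigr|\le\delta
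\]
for all $t\geq0$ outside a set of upper density at most $\delta$.
\end{itemize}
\end{theorem}

The upper density of $S\subset[0,\infty)$ is $\limsup_{T\to\infty}|S\cap[0,T]|/T$. The main term in i) has size $\e$, so $\Theta$ follows the equation
\begin{equation}\label{adler}
\dot\Theta=\sqrt2\,\bigl(v-\gamma^{-1}\sin\Theta\bigr).
\end{equation}
More precisely, we have the following corollary.

\begin{corollary}\label{cor1}
Let $K\ge1$. For all $t_0$ outside a set of upper density at most $CK\e^{1/22}$, the function $\Theta$ stays within $e^{\sqrt2K}\e^{1/22}$ of a solution of \eqref{adler} on $[t_0,t_0+K/\e]$.
\end{corollary}

For $\gamma v<1$, equation \eqref{adler} has two equilibria modulo $2\pi$, which correspond to the two stationary states of \cite{hakim,maris}. For $\gamma v>1$, each of its solutions slips by $2\pi$ in every period $\sqrt2\pi(v^2-\gamma^{-2})^{-1/2}$.

Equation \eqref{adler} is Adler's equation \cite{adler}, or the resistively shunted Josephson junction without capacitance \cite{mccumber}. At a formal level, such phase equations for a strong obstacle, and the damping of a weak link by sound waves, are known in the physical literature; see \cite{hakim,BGB}. We are not aware of an earlier rigorous derivation from \eqref{GP}.

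\subsection{The drag law}
The mean force exerted on the fluid up to time $T$ is $P(T)/T$. Our second result computes it.

\begin{theorem}\label{thm2}
Under the assumptions of Theorem \ref{thm1},
\[
\limsup_{T\to\infty}\Bigl|\frac{P(T)}T-\frac1{\sqrt2}\sqrt{\bigl(v^2-v_{cr}(\gamma)^2\bigr)_+}\Bigr|\le C\e^{23/22}.
\]
\end{theorem}

By \eqref{EP}, multiplying by $v$ gives the growth rate of the energy. Thus the drag sets in with a square-root law, and at leading order it is the same for all finite-energy solutions. In particular, there is no hysteresis at this order: below $v_{cr}$, no initial perturbation can sustain a drag of size $\e$, however large its energy.

The results are asymptotic in $\e$ and averaged in time. We do not construct an exactly periodic solution, and we do not prove that the drag is exactly zero for all data when $v<v_{cr}$. The square-root law is resolved only for $|\gamma v-1|\gg\e^{1/11}$.

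\subsection{Strategy of the proof}
Formally, the current through the impurity is proportional to $\gamma^{-1}\sin\Theta$. If all sound waves are outgoing, the pressure on each side, which drives the phase, is proportional to the emitted flux. Together these two facts give \eqref{adler}. The difficulty is that above the threshold the energy tends to infinity, and the emitted waves are expected to steepen into dispersive shocks. One must show that they never act back on the impurity.

Equation \eqref{GP} is not known to be integrable, but on each half-line it has the Lax pair of Zakharov and Shabat \cite{ZS}. We use it in two ways.

First, the Weyl function satisfies conservation laws whose fluxes contain no derivatives. We find a combination whose density is controlled by the energy and whose flux near the impurity is coercive (Section \ref{sec:weyl}). Conservation laws of this kind are classical \cite{ZS,JM}. Their use for local smoothing is due to Killip and Vi\c{s}an \cite{KV} and to Harrop-Griffiths, Killip and Vi\c{s}an \cite{HKV}. For the Gross-Pitaevskii equation see Koch and Liao \cite{KL}.

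Second, at one edge of the spectral gap the Pr\"ufer angle obeys a Riccati equation in time, driven by the amplitude of the incoming sound wave. By Sturm comparison this angle cannot drift downwards, while linear acoustics shows that the amplitude has almost zero mean. These two facts force the amplitude to be negligible on the slow time scale (Section \ref{sec:rad}).

\section{Preliminaries}
\subsection{Notation}
We set
\[
q=u/\sqrt2,\qquad n=|q|^2,\qquad N=n-\tfrac12,\qquad p=\Im(\bar qq_x),\qquad \mathfrak e=|q_x|^2+N^2.
\]
Then $E=\int\mathfrak e\,dx+\gamma n(0,t)$ and
\begin{equation}\label{q}
iq_t+q_{xx}-ivq_x-2Nq=\gamma\delta q.
\end{equation}
We put $E_T=1+\sup_{[0,T]}E$. For $t\le T$ we have $\|q\|_\infty^3\le CE_T$. Moreover $|q||q_x|\le|q_x|+C\mathfrak e$, because $n\le 2N$ where $n>1$.

The letters $C,c$ denote positive absolute constants, and $\e$ is always small. An estimate holds \emph{for large $T$} if it holds for $T\ge T_0$, where $T_0$ may depend on $u_0$, $\gamma$, $v$ and on the spectral parameter. For a function $f(x,t)$ we write
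\[
\M f(t)=\frac1\e\int_0^\e f(x,t)\,dx,\qquad \av f=\frac1T\int_0^T\M f\,dt.
\]
We fix an even cut-off $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and we set $\chi_L(x)=\chi(x/L)$.

By \cite{AC}, every solution is a limit, in $H^1$ and locally uniformly in time, of \emph{regular} solutions. These have $u_t\in C^0(\R,L^2)$, are locally $H^2$ on the two closed half-lines, and satisfy $u_x(0^+)-u_x(0^-)=\gamma u(0)$. The identities of this section are computed for regular solutions and extend by continuity.

\subsection{Two a priori estimates}
The local conservation laws read
\begin{equation}\label{laws}
N_t+(2p-vN)_x=0\ \text{ on }\R,\qquad p_t+\Pi_x=0\ \text{ for }x\ne0,
\end{equation}
where $\Pi=2|q_x|^2+N^2+N-vp-\frac12N_{xx}$. An integration by parts gives
\begin{equation}\label{Plim}
P(t)=\lim_{L\to\infty}\int\chi_L\,\bigl(p(t)-p(0)\bigr)\,dx.
\end{equation}

\begin{lemma}\label{energy}
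For large $T$ we have $E_T\le C\e^2T$.
\end{lemma}
\begin{proof}
For $L\ge1$ and $t\le T$ we have $|\int\chi_L'\Pi\,dx|\le C\bigl(E_T/L+(E_T/L)^{1/2}\bigr)$. We test the momentum law with $\chi_L-\chi_T$ and let $L\to\infty$. This gives
\[
P(t)=\int\chi_T\bigl(p(t)-p(0)\bigr)dx-\int_0^t\!\!\int\chi_T'\Pi,\qquad\text{so}\qquad |P(t)|\le C\bigl(E_T+\sqrt{TE_T}\bigr).
\]
Since $v$ is small, \eqref{EP} yields $E_T\le C(1+E(0)+v^2T)$.
\end{proof}

\begin{lemma}\label{virial}
For large $T$ and all $\ell\in[\e,T]$,
\begin{equation}\label{rough}
\frac1{T\ell}\int_0^T\!\!\int_{-\ell}^{\ell}(|q_x|^2+n^2)\,dx\,dt\le C.
\end{equation}
Moreover $\av{n(0,\cdot)}+\av{n(\pm x,t)}\le C\e^2$.
\end{lemma}
\begin{proof}
If $X$ has compact support, $X'$ is Lipschitz and $X(0)=0$, then \eqref{laws} and the jump condition give
\[
\frac d{dt}\int Xp=\int X'\bigl(2|q_x|^2+n^2-\tfrac14-vp\bigr)+\frac12\int X''n_x+\gamma X'(0)n(0,t).
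\]
Let $l=4\ell$ and $X_0(x)=x/(l+|x|)$. On $x>0$ put $y=l+x$, so that $X_0'=l/y^2$. Expanding $|q_x-\frac3{2y}q|^2\ge0$ gives
\[
\frac43\frac{|q_x|^2}{y^2}-\frac{n_x}{y^3}\ge\partial_x\Bigl(\frac n{y^3}\Bigr).
\]
Using this on both half-lines, together with $\gamma l\ge4$ and $\int X_0'=2$, we see that for $X=X_0$ the right-hand side of the identity is at least
\[
c\int X_0'(|q_x|^2+n^2)+\frac{\gamma}{2l}n(0,t)-C.
\]
Replacing $X_0$ by $X=\chi_TX_0$ changes it by $O(E_T/T+(E_T/T)^{1/2})$. Also $|\int Xp|\le C(E_T+\sqrt{TE_T})$. Averaging in time and using Lemma \ref{energy}, we obtain \eqref{rough} and, with $\ell=\e$, the bound on $n(0,\cdot)$. Finally $n(\pm x,t)\le2n(0,t)+2\e\int_{-\e}^\e|q_x|^2$ for $0<x<\e$.
\end{proof}

\section{The Lax pair on a half-line}\label{sec:lax}
In this section we introduce the spectral variables. The functions $q^\pm(x,t)=q(\pm x,t)$ solve \eqref{q} on $x>0$, with velocities $\pm v$. We treat them together: when the superscript is omitted, $q$ stands for either of them and $v$ for the corresponding velocity.

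For $\lambda=\xi+i\eta\in\mathbf C$ consider
\begin{equation}\label{lax}
\Psi_x=\mathbf U\Psi,\quad\Psi_t=\mathbf V\Psi,\qquad
\mathbf U=\begin{pmatrix}-i\lambda&q\\\bar q&i\lambda\end{pmatrix},\quad
\mathbf V=(2\lambda+v)\mathbf U+i\begin{pmatrix}-N&q_x\\-\bar q_x&N\end{pmatrix}.
\end{equation}

\begin{lemma}\label{laxlemma}
Every solution of the first equation at $t=0$ extends to a continuous solution $\Psi\in H^1_{loc}([0,\infty)^2)$ of both equations. If $\lambda$ is real, the property $\Psi_2=\bar\Psi_1$ is preserved. If $\eta>0$, there is a non-zero solution, unique up to a factor, with $\Psi(\cdot,t)\in L^2(\R_+)$ for all $t$, and it satisfies $|\Psi_1|<|\Psi_2|$.
\end{lemma}

The proof is standard and is given in Appendix \ref{app}. We choose a non-zero solution with $\Psi_2=\bar\Psi_1$ when $\lambda$ is real, and the square-integrable one when $\eta>0$. The ratio $m=\Psi_1/\Psi_2$ satisfies
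\begin{equation}\label{ric}
m_x=q-2i\lambda m-\bar qm^2,\qquad m_t=(2\lambda+v)m_x+i(q_x-2Nm+\bar q_xm^2).
\end{equation}

\subsection{Real spectral parameters}
For real $\lambda$ we write $m=e^{i\varphi_\lambda}$, with a continuous Pr\"ufer angle $\varphi_\lambda$. Then
\begin{equation}\label{pruefer}
\partial_x\varphi_\lambda=2\Im(qe^{-i\varphi_\lambda})-2\lambda,\qquad
\partial_t\varphi_\lambda=(2\lambda+v)\partial_x\varphi_\lambda+2\Re(q_xe^{-i\varphi_\lambda})-2N.
\end{equation}
The angle $\varphi=\varphi_0$ will serve as the phase of the fluid. Unlike $\arg q$, it is also defined at the zeros of $q$. We set
\[
z=a+ib=qe^{-i\varphi},\qquad g=g_1+ig_2=q_xe^{-i\varphi},\qquad h=h_1+ih_2=g+\tfrac12.
\]
These variables satisfy
\begin{equation}\label{ab}
\varphi_x=2b,\qquad a_x=g_1+2b^2,\qquad b_x=g_2-2ab,\qquad\tfrac12\varphi_t=g_1-N+vb=h_1-n+vb.
\end{equation}
For every $\lambda$, real or not, the function $\zeta=me^{-i\varphi}$ satisfies
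\begin{align}
\zeta_x&=a(1-\zeta^2)+ib(1-\zeta)^2-2i\lambda\zeta,\label{zx}\\
\zeta_t&=v\zeta_x+2\lambda(z-\bar z\zeta^2)-4i\lambda^2\zeta+ig_1(1-\zeta)^2-g_2(1-\zeta^2).\label{zt}
\end{align}

\begin{lemma}\label{blemma}
For $t\le T$ we have $\|b\|_{L^2(\R_+)}^2+\|p-b-(ab)_x\|_{L^1(\R_+)}\le CE_T$.
\end{lemma}
\begin{proof}
From $\bar qq_x=\frac12N_x+ip=\bar zg$ we get $ng_1=\frac12aN_x-bp$ and $p=ag_2-bg_1$. Combined with \eqref{ab}, these give
\[
2b^2=\partial_x(a-aN)+3Ng_1+2b^2N+2bp,\qquad p-b-(ab)_x=2b(N-g_1)-4b^3.
\]
Distinguishing $n\le1$ from $n>1$, we find $|2b^2N+2bp|\le b^2+C\mathfrak e$ and $|b|^3\le b^2+4N^2$. Integrating the first identity bounds $\|b\|_2^2$, and the second identity gives the other bound.
\end{proof}

The next lemma expresses that the waves which can come back to the impurity are only those present initially.

\begin{lemma}\label{sturm}
If $0<\lambda<1/\sqrt2$, then $\psi=\varphi_\lambda-\varphi$ is bounded from below on $[0,\e]\times[0,\infty)$.
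\end{lemma}
\begin{proof}
We first show that $\psi(\cdot,0)$ is bounded. For large $x$ write $q(x,0)=|q|e^{i\theta}$, where $\theta_x\in L^2$ and $|q|\to1/\sqrt2$. For $\lambda'\in\{0,\lambda\}$, the function $Y=\varphi_{\lambda'}-\theta$ solves
\[
Y_x=-2\lambda'-2|q|\sin Y-\theta_x.
\]
Since $\lambda'<1/\sqrt2$, for large $x$ the term $-2\lambda'-2|q|\sin Y$ is uniformly negative on an arc around $\pi/2$, and uniformly positive on an arc around $-\pi/2$. Crossing one of these arcs against this drift costs a fixed amount of $\int\theta_x^2$. Hence $Y$ is bounded.

Now fix $t>0$. We can choose $x_j\to\infty$ such that the second equation in \eqref{pruefer} holds on the lines $x=x_j$, such that $\int_0^t|q_x(x_j,s)|ds\to0$, and such that $q(x_j,\cdot)$ converges uniformly on $[0,t]$ to a constant $q_\infty$ of modulus $1/\sqrt2$. The last property uses $u-u_0\in C^0(\R,H^1)$. The limit equation
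\[
\dot\varphi_{\lambda'}=2(2\lambda'+v)\bigl(\Im(q_\infty e^{-i\varphi_{\lambda'}})-\lambda'\bigr)
\]
has equilibria, so its solutions vary by at most $2\pi$. Therefore $|\psi(x_j,t)-\psi(x_j,0)|\le5\pi$ for large $j$.

Finally, $\psi_x=-2\lambda<0$ wherever $\psi\in2\pi\mathbf Z$. For $x\le\e$ this gives
\[
\psi(x,t)\ge\psi(x_j,t)-2\pi\ge\inf\psi(\cdot,0)-7\pi.\qedhere
\]
\end{proof}

\subsection{Complex spectral parameters}
We now take $\lambda=\mu e^{i\pi/4}$ or $\lambda=\mu e^{3i\pi/4}$, with $\mu\ge\mu_0$ and $\mu_0$ a large absolute constant. We set
\[
w=\frac{1+\zeta}{1-\zeta},\qquad F=\frac{1+|w|^2}{\Re w}=2\,\frac{1+|m|^2}{1-|m|^2},\qquad y=\bar qm=\bar z\zeta,
\]
and
\[
w_*=\Bigl(1-\frac1{2\lambda^2}\Bigr)^{1/2},\qquad\zeta_*=\frac{w_*-1}{w_*+1},\qquad y_*=i\lambda(w_*-1),
\]
with the principal square root. Note that $\Re w>0$, $|\zeta_*|\le C\mu^{-2}$, $|y_*|\le C\mu^{-1}$ and $y_*^2+2i\lambda y_*=\frac12$. Equation \eqref{zx} becomes
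\begin{equation}\label{wx}
w_x=2aw+2ib-i\lambda(w^2-1).
\end{equation}
For $v=0$, the black soliton gives the stationary solution
\begin{equation}\label{kink}
q_*=-\tfrac1{\sqrt2}\tanh(x/\sqrt2),\qquad\varphi=0,\qquad w=w_*-iq_*/\lambda
\end{equation}
of all these equations. Thus $\zeta_*$ is the value of its Weyl function at $x=0$.

\begin{lemma}\label{Flemma}
If $F(x,t)\ge S\ge4$, then $|q(x',t)|\ge c\mu S$ for some $x'\in[x,x+C/(\mu S)]$. In particular $F\le C(1+\|q\|_\infty)$.
\end{lemma}
\begin{proof}
Write $|m|=\tanh(\tau/2)$, so that $F=2\cosh\tau$ and $\sinh\tau(x)\ge S/4$. By \eqref{ric}, $\tau_x\ge2\eta\sinh\tau-2|q|$. If $|q|\le\eta S/8$ on $[x,x+4/(\eta S)]$, then $\tau$ increases there and $(\sinh\tau)_x\ge\eta\sinh^2\tau$. Hence $\tau$ blows up in this interval, which is impossible.
\end{proof}

We write $f=O_*(\rho)$ if $f=\partial_xf_1+f_2$ where, for all $t\le T$,
\[
\|f_1\|_{L^\infty(\R_+)}\le C_\mu E_T^{2/3},\qquad\|f_2\|_{L^1(\R_+)}\le C\rho E_T.
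\]
For instance, $p-b=O_*(1)$ by Lemma \ref{blemma}.

\begin{lemma}\label{ylemma}
The function $e=m-2y_*q$ satisfies $\int_0^\infty(1+n)|e|^2dx\le CE_T$ for $t\le T$, and
\[
y=y_*+\frac N{2i\lambda w_*}-i\Bigl(1-\frac1{w_*}\Bigr)p+O_*(\mu^{-1}).
\]
\end{lemma}
\begin{proof}
By \eqref{ric},
\[
e_x=-2i\lambda e-\bar q(m+2y_*q)e-4y_*^2Nq-2y_*q_x.
\]
It follows that $\frac12(|e|^2)_x\ge(1+n)|e|^2-C\mathfrak e$. Indeed, where $n\le1$ we use that $\Re(-2i\lambda)=2\eta$ is large. Where $n>1$ we use $|e|\le C|q|$ and $n\le2N$. Integration gives the first claim.

Consequently $\tilde y=y-y_*=\bar qe+2y_*N$ satisfies $\|\tilde y\|_2^2\le CE_T$. We multiply the first equation in \eqref{ric} by $\bar q$ and use $\bar q_xq=\frac12n_x-ip$. This gives
\[
2i\lambda w_*\tilde y=N-2iy_*p-\tilde y^2+\bar q_xe-\partial_x(y-y_*n),
\]
which is the second claim.
\end{proof}

\section{The Weyl function near the impurity}\label{sec:weyl}
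In this section we show that, on average in time, the Weyl function near the impurity is that of the black soliton.

\begin{proposition}\label{weyl}
Let $\lambda=\mu e^{i\pi/4}$ with $\mu_0\le\mu\le1/\e$. For large $T$,
\[
\av{|\zeta-\zeta_*|^2}\le C\e^{3/2}\mu^{-5/2}.
\]
\end{proposition}
\begin{proof}
\emph{Step 1: a conservation law with coercive flux.} In this step and the next, the spectral parameter is either $\mu e^{i\pi/4}$ or $\mu e^{3i\pi/4}$. By \eqref{zt},
\[
w_t=(2\lambda+v)w_x+2i\lambda b(w^2-1)+2ig_1-2g_2w.
\]
Together with \eqref{ab} and \eqref{wx}, this gives
\[
w_t=\partial_x\bigl[(2\lambda+v-2b)w+2ia\bigr].
\]
Next, \eqref{lax} shows that $I=\log(|\Psi_2|^2-|\Psi_1|^2)$ satisfies
\[
I_x=-\eta F,\qquad I_t=-\eta(4\xi+v)F-\frac{8\eta\,\Im y}{1-|m|^2}.
\]
Therefore
\[
F_t=\partial_x\Bigl[(4\xi+v)F+\frac{4a\Im w-2b(|w|^2-1)}{\Re w}\Bigr].
\]
We combine the two laws. Let
\[
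k=\frac1{2\mu^4(\Re w_*)^2},\qquad d(w)=\frac F{4\xi}+\frac k2\Re(\lambda w).
\]
Then, after subtracting a constant from the flux,
\begin{equation}\label{dlaw}
\partial_td=\partial_xG,\qquad G=B(w)+a\,\alpha(w)+b\,\beta(w)+v\,d(w),
\end{equation}
where
\begin{gather*}
B(w)=F(w)-F(w_*)+k\Re\bigl(\lambda^2(w-w_*)\bigr),\\
\alpha(w)=\frac{\Im w}{\xi\Re w}-k\eta,\qquad\beta(w)=-\frac{|w|^2-1}{2\xi\Re w}-k\Re(\lambda w).
\end{gather*}
Since $w_*^2-1=-1/(2\lambda^2)$, the differential of $F$ at $w_*$ is $w\mapsto-k\Re(\lambda^2w)$, and
\begin{equation}\label{imw}
\Im w_*=k\xi\eta\,\Re w_*.
\end{equation}
In particular $\alpha(w_*)=0$ and
\[
B(w)=\frac1{\Re w}\Bigl[\Bigl(1-\frac{\Re w}{\Re w_*}\Bigr)^2+\Bigl(\Im w-\frac{\Re w}{\Re w_*}\Im w_*\Bigr)^2\Bigr].
\]
Hence $B$ is comparable to $|\zeta-\zeta_*|^2/(1-|\zeta|^2)$, and $B\le CF\le C(1+B)$, uniformly in $\mu$.

Each $f\in\{\alpha,\beta,d\}$ is bounded by $CF/\mu$ and has gradient $O(1/\mu)$ near $w_*$. Thus
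\begin{equation}\label{coef}
|f(w)-f(w_*)|\le C\mu^{-1}(\sqrt B+B).
\end{equation}
Under the change $(\lambda,w)\to(-\bar\lambda,\bar w)$, the functions $B,\alpha$ are invariant, while $\beta,d$ change sign. We denote by $\sum$ the sum over the two spectral parameters.

\smallskip
\emph{Step 2: the density is controlled by the energy.} Computing $\partial_x\log(1-|m|^2)$ from \eqref{ric}, and $\partial_x\log(1-\zeta)$ from \eqref{zx}, we find
\[
F=2-\frac2\eta\Re y-\frac1\eta\partial_x\log(1-|m|^2),\qquad
\Re(\lambda w)=\xi+b+\Im y+\partial_x\arg(1-\zeta).
\]
We insert Lemmas \ref{blemma}, \ref{Flemma} and \ref{ylemma}. The coefficient of $p$ in $d$ is
\[
-\frac{\Im w_*}{2\xi\eta|w_*|^2}+\frac{k\Re w_*}{2|w_*|^2},
\]
which vanishes by \eqref{imw}. So $d=c_\lambda+c'_\lambda N+O_*(\mu^{-3})$. Both constants change sign under $\lambda\to-\bar\lambda$, because $y_*$ and $2i\lambda w_*$ are then replaced by their conjugates. Hence
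\begin{equation}\label{dsum}
\sum d=O_*(\mu^{-3}).
\end{equation}

We claim that $L^{-1}\int_L^{2L}|\sum G|\,dx\to0$ as $L\to\infty$, boundedly for $t\le T$. The variables $(a,b,\zeta)$ stay in a compact set on which $G$ is continuous. Since $b,N,e\in L^2$, they approach in the mean one of the two states $a=\pm1/\sqrt2$, $b=0$, $\zeta=2y_*a$. These are the two ends of \eqref{kink}. Along that stationary solution the flux $B+a\alpha$ is constant, and it vanishes at $x=0$. So it vanishes at both ends. The remaining terms $vd$ cancel in the sum, and the claim follows.

We now test \eqref{dlaw} with $\chi_L$ on $(x,\infty)\times(0,T)$, let $L\to\infty$, and average over $x\in(0,\e)$. By \eqref{dsum} and Lemma \ref{energy}, for large $T$,
\begin{equation}\label{meanG}
\Bigl|\Bigl\langle\sum G\Bigr\rangle\Bigr|\le C\mu^{-3}\e^2.
\end{equation}
We have $\sum\beta(w_*)=\sum d(w_*)=0$ and $\alpha(w_*)=0$. Hence \eqref{coef} and Young's inequality give
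\[
\sum G\ge\sum\Bigl(\tfrac12B-C\mu^{-2}(n+\e^2)-C\mu^{-1}|q|F\,1_{\{|q|>c\mu\}}\Bigr).
\]
Set $\Lambda=\mu F$. Using \eqref{meanG} and Lemma \ref{virial}, we obtain
\begin{equation}\label{almost}
\sum\av B\le C\mu^{-2}\e^2+C\mu^{-2}\sum\av{|q|\Lambda1_{\{|q|>c\mu\}}}.
\end{equation}

\emph{Step 3: large amplitudes.} Suppose that $\Lambda(x,t)>s\ge4\mu$ for some $x\in(0,\e)$. By Lemma \ref{Flemma}, $|q|\ge cs$ at a point of $[0,\ell]$, where $\ell=\e+C/s$. Either $|q|\ge cs/2$ on this whole interval, or $|q|$ drops by a factor of two in it. Since $\bigl|\partial_x|q|^3\bigr|\le C(|q_x|^2+n^2)$, in both cases
\[
\int_0^\ell(|q_x|^2+n^2)\,dx\ge c's^3.
\]
By \eqref{rough}, $\av{1_{\{\Lambda>s\}}}\le C(s^{-4}+\e s^{-3})$ for all $s\ge4\mu$. Hence $\av{\Lambda^21_{\{\Lambda>s\}}}\le C(s^{-2}+\e s^{-1})$. Splitting according to whether $\Lambda\le s$, we get
\[
\av{|q|\Lambda1_{\{|q|>c\mu\}}}\le C\frac{s\e^2}\mu+C\e\,(s^{-2}+\e s^{-1})^{1/2}.
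\]
For $s=4(\mu/\e)^{1/2}$ the right-hand side is at most $C\e^{3/2}\mu^{-1/2}$. We conclude by \eqref{almost}.
\end{proof}

From now on we set
\[
\sigma=\e^{12/11}.
\]
A function $f(x,t)$ on $(0,\e)\times(0,\infty)$ is called \emph{negligible}, written $f\sim0$, if $f=\partial_tA+R$ where, for large $T$,
\[
\av{|A|}\le C\sqrt\sigma,\qquad\av{|R|}\le C\sigma,\qquad\sup_{x\le\e,\,t\le T}|A|\le CE_T^{1/3}.
\]
If $f\sim0$, then $\M f\sim0$. We call $f$ a \emph{multiplier} if $|f|\le C$ and $\av{|f_t|^2}\le C$ for large $T$. By \eqref{ab} and \eqref{rough}, $\av{|h|^2+\varphi_t^2}\le C$. In particular $e^{i\varphi}$ and $e^{i\M\varphi}$ are multipliers.

\begin{corollary}\label{hcor}
There are real functions $S_1,S_2$, with $\av{S_1^2+S_2^2}\le C\sigma$ for large $T$, such that $fh_j\sim fS_j$ for every multiplier $f$ and $j=1,2$. In particular $\e fh_j\sim0$.
\end{corollary}
\begin{proof}
Take $\mu=\e^{-3/11}$ and $D=\zeta-\zeta_*$. Proposition \ref{weyl} gives $\av{|D|^2}\le C\sigma^2$. Since $(1-\zeta_*)^2+8\lambda^2\zeta_*=0$, equation \eqref{zt} reads
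\[
ih_1(1-\zeta_*)^2-h_2(1-\zeta_*^2)=D_t+O\bigl(\mu^2|D|+\mu|q|+\mu\e\bigr)+O(|h||D|).
\]
The left-hand side is a uniformly invertible real-linear function of $h$. Thus $h_j=\partial_tA_j+S_j+R_j$ with $|A_j|\le C|D|$ and
\[
\av{S_j^2}\le C(\mu^4\sigma^2+\mu^2\e^2)\le C\sigma,\qquad\av{|R_j|}\le C\sigma.
\]
Finally $fh_j=\partial_t(fA_j)+fS_j+(fR_j-f_tA_j)$, and $\av{|f_tA_j|}\le C\sigma$. The last assertion follows from $\e\le\sqrt\sigma$.
\end{proof}

\section{The Josephson relation and the radiation condition}\label{sec:rad}
In this section we derive the two relations that make up \eqref{adler}. We restore the superscripts $\pm$ where both half-lines occur, and we set
\[
\Phi_\pm=\M\varphi^\pm,\qquad\kappa(x)=(1-|x|/\e)_+.
\]
By \eqref{ab}, for $0\le x\le\e$ we have
\begin{equation}\label{osc}
|\varphi^\pm(x,t)-\Phi_\pm(t)|\le2\e\,\M|q^\pm|(t).
\end{equation}

\subsection{The current through the impurity}
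\begin{lemma}\label{joseph}
We have $\M b^\pm\sim\mp\frac1{2\gamma}\sin(\Phi_--\Phi_+)$.
\end{lemma}
\begin{proof}
Testing \eqref{q} with $\kappa$ gives
\[
\gamma q(0,t)=\sum_\pm\M\bigl[e^{i\varphi^\pm}(h^\pm-\tfrac12)\bigr]+i\frac d{dt}\int\kappa q-\int\kappa\,(ivq_x+2Nq).
\]
We multiply by $\gamma^{-1}e^{-i\Phi_+}$ and recall that $\gamma^{-1}\le\e$. The terms containing $h^\pm$ are negligible by Corollary \ref{hcor}. The last two terms are negligible by Lemma \ref{virial}, after an integration by parts in time for the first of them. Using \eqref{osc}, we obtain
\[
z^+(0,t)\sim q(0,t)e^{-i\Phi_+}\sim-\frac1{2\gamma}\bigl(1+e^{i(\Phi_--\Phi_+)}\bigr).
\]
Moreover, by \eqref{ab}, Corollary \ref{hcor} and Lemma \ref{virial},
\[
\M b^+-b^+(0,t)=\int_0^\e\kappa\,(h_2^+-2a^+b^+)\,dx\sim0.
\]
Taking imaginary parts proves the claim for $b^+$. The other side is symmetric.
\end{proof}

\subsection{The radiation condition}
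Fix a smooth non-increasing function $\omega$ on $[0,\infty)$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $\omega_T(t)=\omega(t/T)$. If $f\sim0$, then $|\av{\omega_Tf}|\le C\sigma$ for large $T$. We begin with the information provided by linear acoustics, which concerns only long averages.

\begin{lemma}\label{acoustic}
For large $T$ we have $|\av{\omega_T(\varphi^+_t+\varphi^-_t)}|\le C\e^2$.
\end{lemma}
\begin{proof}
On each half-line set
\[
\rho=\frac N{\sqrt2}-b,\qquad J=\frac{2p-vN}{\sqrt2}+\frac{\varphi_t}2,\qquad c_0=\sqrt2+v.
\]
By \eqref{laws} and \eqref{ab},
\[
\rho_t+J_x=0,\qquad J+c_0\rho=\sqrt2(p-b)-2b^2+a_x.
\]
The function $W(x,t)=\omega((t+x/c_0)/T)$ satisfies $W_t=c_0W_x$ and vanishes for $t\ge T$. Hence, for almost every $x_0\in(0,\e)$,
\[
\int_0^T(WJ)(x_0,t)\,dt=-\int_{x_0}^\infty(W\rho)(x,0)\,dx-\int_0^T\!\!\int_{x_0}^\infty W_x\,(J+c_0\rho)\,dx\,dt.
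\]
The first term on the right is $o(T)$, because $\rho(\cdot,0)\in L^2$. The second is $O(E_T)$ by Lemma \ref{blemma}, after integrating the terms $a_x$ and $(ab)_x$ by parts. Since $W(x_0,t)=\omega_T(t)+O(1/T)$ and $\av{|J|}\le C$, we get $|\av{\omega_TJ^\pm}|\le C\e^2$ for large $T$.

Finally, the mass law on the whole line gives
\[
\M(2p^+-vN^+)+\M(2p^-+vN^-)=-\frac d{dt}\int\kappa N,
\]
and the weighted average of the right-hand side tends to zero. Adding the estimates for $J^+$ and $J^-$ concludes the proof.
\end{proof}

We now turn this into a statement valid on the slow time scale. The quantity $\mathcal I$ below is the amplitude of the incoming sound wave.

\begin{proposition}\label{radiation}
On each half-line,
\[
\mathcal I:=\frac12\varphi_t+\frac1{\sqrt2}\Bigl(b+\frac v2\Bigr)\sim0.
\]
\end{proposition}
\begin{proof}
Take $\lambda=1/\sqrt2-\e^2$ and $\vartheta=\varphi_\lambda-\varphi-\pi$, so that $\zeta=-e^{i\vartheta}$. Equations \eqref{zx} and \eqref{zt} become
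\begin{align*}
\vartheta_x&=2a\sin\vartheta-2b(1+\cos\vartheta)-2\lambda,\\
\vartheta_t&=v\vartheta_x+4\lambda(a\sin\vartheta-b\cos\vartheta)-4\lambda^2+(1-2h_1)(1+\cos\vartheta)-2h_2\sin\vartheta.
\end{align*}
In particular, smooth periodic functions of $\vartheta$ are multipliers. Using the last identity in \eqref{ab}, we rewrite the second equation as
\begin{equation}\label{theta}
\vartheta_t+(1-\cos\vartheta)+4\mathcal I=2(1-\cos\vartheta)h_1-2\sin\vartheta\,h_2+R,
\end{equation}
where $|R|\le C(|q||\sin\frac\vartheta2|+n+\e^2)$.

We multiply \eqref{theta} by $\omega_T$, average, and add the two sides. Put $Z=\sum_\pm\av{\omega_T(1-\cos\vartheta^\pm)}$. For large $T$ the other terms are estimated as follows.
\begin{itemize}
\item[i)] By Lemma \ref{sturm}, $\vartheta$ is bounded from below. Since $\omega_T$ is non-increasing, an integration by parts gives $\av{\omega_T\vartheta_t}\ge-\sigma$.
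\item[ii)] In $\mathcal I^++\mathcal I^-$ the velocities cancel, and $\M b^++\M b^-\sim0$ by Lemma \ref{joseph}. With Lemma \ref{acoustic}, this gives $|\av{\omega_T(\mathcal I^++\mathcal I^-)}|\le C\sigma$.
\item[iii)] The coefficients of $h_1$ and $h_2$ are $O(|\sin\frac\vartheta2|)$. By Corollary \ref{hcor} and Lemma \ref{virial}, the right-hand side contributes at most $C\sqrt{\sigma Z}+C\sigma$.
\end{itemize}
Therefore $Z\le C\sigma$. This holds for all large $T$, and $\omega=1$ on $[0,\frac12]$. Hence, on each side,
\begin{equation}\label{thetasmall}
\av{1-\cos\vartheta}\le C\sigma\qquad\text{for large }T.
\end{equation}

We now multiply \eqref{theta} by $\cos\vartheta$. By \eqref{thetasmall}, the terms $\vartheta_t\cos\vartheta=\partial_t\sin\vartheta$, $(1-\cos\vartheta)\cos\vartheta$ and $R\cos\vartheta$ are negligible. By \eqref{thetasmall} and Corollary \ref{hcor}, so is $fh_j$ for every multiplier $f=O(|\sin\frac\vartheta2|)$. It follows that $\mathcal I\cos\vartheta\sim0$. Since $\mathcal I=h_1+O(|q|+n+\e)$, the same facts give $\mathcal I(1-\cos\vartheta)\sim0$. Adding the two relations proves the proposition.
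\end{proof}

\section{Proofs of the main results}
In this section we combine the two relations of Section \ref{sec:rad}, and then we compute the drag.

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{radiation} and Lemma \ref{joseph},
\[
\dot\Phi_\pm=\mp\frac1{\sqrt2}\Bigl(v-\frac{\sin(\Phi_--\Phi_+)}\gamma\Bigr)+\dot A_\pm+R_\pm,
\]
where $A_\pm,R_\pm$ are real and satisfy the bounds in the definition of a negligible function. We set
\[
\phi_\pm=\Phi_\pm-A_\pm+\pi.
\]
Replacing $\Phi_--\Phi_+$ by $\Theta$ in the sine produces an error of average size at most $C\e\sqrt\sigma\le C\sigma$. This proves i).

For ii) we use the uniqueness theorem of Borg--Marchenko type for Dirac operators \cite{CG}: a locally integrable potential $q$ on $[0,\infty)$ is determined by its Weyl function $\lambda\mapsto m(0)$, which is analytic for $\Im\lambda>0$.

Suppose that ii) fails for some $L,\delta$. Then there are solutions with $\e_j\to0$ for which, say on the side $+$, the inequality fails on a proportion at least $\delta/2$ of $[0,T_j]$. The times $T_j$ can be taken as large as we wish. Fix distinct numbers $\mu_i\in[\mu_0,2\mu_0]$ and let $\lambda_i=\mu_ie^{i\pi/4}$.

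We apply Chebyshev's inequality to \eqref{rough}, Proposition \ref{weyl}, \eqref{osc} and the bound on $A_+$. For the first two, we sum over the scales $\ell=i$ and over the parameters $\lambda_i$, $i\le j$, with weights $2^{-i}$. We find times $t_j$ at which the inequality fails, and points $x_j\in(0,\e_j)$, with the following properties:
\begin{itemize}
\item the functions $q(\cdot,t_j)$ are bounded in $H^1_{loc}([0,\infty))$;
\item $\varphi(x_j,t_j)+\pi-\phi_+(t_j)\to0$;
\item $\zeta(x_j,t_j)\to\zeta_*$ for each spectral parameter $\lambda_i$.
\end{itemize}
A subsequence of $e^{-i\varphi(x_j,t_j)}q(x_j+\cdot,t_j)$ converges locally uniformly to some $\tilde q$. For each $\lambda_i$, the corresponding solutions of the first equation in \eqref{ric} converge to a solution $\tilde m$ with potential $\tilde q$. It satisfies $|\tilde m|\le1$ and $\tilde m(0)=\zeta_*$. By \eqref{flux} below, the bound $|\tilde m|\le1$ means that $\tilde m$ comes from the square-integrable solution.

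Thus $\tilde q$ and $q_*$ have the same Weyl function at every $\lambda_i$, and hence everywhere by analyticity. So $\tilde q=q_*$, that is,
\[
e^{-i\phi_+(t_j)}u(x,t_j)\to\tanh(x/\sqrt2)\qquad\text{uniformly on }[0,L].
\]
This contradicts the choice of $t_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $r=r_--r_+$. The long-time average in $t_0$ of $\int_{t_0}^{t_0+K/\e}|r|\,dt$ is at most $CK\e^{1/11}$. Hence this integral is at most $\e^{1/22}$ outside a set of upper density $CK\e^{1/22}$. The right-hand side of \eqref{adler} has Lipschitz constant at most $\sqrt2\e$, and Gr\"onwall's lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We first relate the momentum to the phase. By \eqref{Plim} and Lemma \ref{blemma},
\[
P(T)=\lim_{L\to\infty}\int_0^\infty\chi_L\,\bigl[p^+-p^-\bigr]_{t=0}^{t=T}\,dx,\qquad
\int_0^\infty\chi_L(p^\pm-b^\pm)\,dx=O(E_T).
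\]
Since $b=\varphi_x/2$,
\[
\int_0^\infty\chi_L\,[b]_{t=0}^{t=T}\,dx=-\frac12\bigl[\varphi(0,t)\bigr]_{t=0}^{t=T}-\frac12\int_0^T\!\!\int_0^\infty\chi_L'\varphi_t\,dx\,dt.
\]
The last term tends to zero as $L\to\infty$, because $\varphi_t$ is bounded in $L^2(\R_+)$ for $t\le T$ by \eqref{ab} and Lemma \ref{blemma}. Using \eqref{osc}, the bound on $A_\pm$ and Lemma \ref{energy}, we obtain for large $T$
\begin{equation}\label{PTheta}
\Bigl|\frac{P(T)}T-\frac{\Theta(T)-\Theta(0)}{2T}\Bigr|\le C\e^2.
\end{equation}

It remains to compute the mean growth of $\Theta$. Let $j=1/\gamma$ and $\Omega=\sqrt{(v^2-j^2)_+}$. Set
\[
v'=\max(v,j+\sigma),\qquad\Omega'=\sqrt{v'^2-j^2},\qquad H(\theta)=\Omega'\int_0^\theta\frac{ds}{v'-j\sin s}.
\]
The function $H(\theta)-\theta$ is periodic. Moreover $0<H'\le C\sqrt{\e/\sigma}$ and $\Omega'\le\Omega+C\sqrt{\e\sigma}$. Since $v\le v'$, Theorem \ref{thm1} gives
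\[
\frac d{dt}H(\Theta)\le\sqrt2\,\Omega'+C\sqrt{\e/\sigma}\,|r|.
\]
Hence $\limsup\Theta(T)/T\le\sqrt2\,\Omega+C\sqrt{\e\sigma}$.

If $v\ge j+\sigma$, then $v'=v$, and the same computation gives $\liminf\Theta(T)/T\ge\sqrt2\,\Omega-C\sqrt{\e\sigma}$. If $v<j+\sigma$, then $\Omega\le C\sqrt{\e\sigma}$. In this case the same lower bound follows by applying the upper bound to $-\Theta$, which solves the equation with velocity $-v$.

Finally, $\sqrt{\e\sigma}=\e^{23/22}$. By \eqref{vcr}, replacing $j$ with $v_{cr}$ changes $\Omega$ by $O(\e^2)$. The theorem now follows from \eqref{PTheta}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{laxlemma}}\label{app}
For a regular solution, equation \eqref{q} on $x>0$ is equivalent to $\mathbf U_t-\mathbf V_x+[\mathbf U,\mathbf V]=0$. Fix $x_1>0$. We solve the $t$-equation on the line $x=x_1$, and then the $x$-equation for each $t$. The function $\Psi_t-\mathbf V\Psi$ solves the $x$-equation and vanishes at $x_1$. Hence it vanishes identically.

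In the general case, let $q^j$ be regular solutions converging to $q$. Along a subsequence, there is $x_1$ such that $q^j_x(x_1,\cdot)\to q_x(x_1,\cdot)$ in $L^2_{loc}$. The solutions $\Psi^j$ with a given value at $(x_1,0)$ then converge locally uniformly. Both equations pass to the limit in $L^2_{loc}$. For real $\lambda$, both equations commute with the map $(\Psi_1,\Psi_2)\mapsto(\bar\Psi_2,\bar\Psi_1)$, so the property $\Psi_2=\bar\Psi_1$ is preserved.

Let $\eta>0$. Dirac operators are in the limit point case at infinity \cite{CG}. So at $t=0$ the square-integrable solutions form a one-dimensional space. Fix $T>0$. Every unit interval contains a point at which the $t$-equation holds and $\int_0^T|\mathbf V|\,dt$ is bounded by a constant independent of the interval. Since $\mathbf U$ is bounded, it follows that $|\Psi(x,t)|\le C_T|\Psi(x,0)|$ for all $x\ge0$ and $t\le T$. Thus $\Psi(\cdot,t)$ remains square-integrable. Finally,
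\begin{equation}\label{flux}
\partial_x\bigl(|\Psi_2|^2-|\Psi_1|^2\bigr)=-2\eta|\Psi|^2.
\end{equation}
Integrating from $x$ to infinity gives $|\Psi_1|<|\Psi_2|$. Conversely, \eqref{flux} shows that a solution with $|\Psi_1|\le|\Psi_2|$ on $\R_+$ is square-integrable. \qed

\end{document}
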